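\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ad}{\mathbb{A}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bd}{\mathbf{d}}
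\newcommand{\bk}{\mathbf{k}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\UT}{\mathrm{UT}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}

\title[Manin's conjecture for unipotent groups over function fields]{Manin's conjecture for equivariant compactifications of unipotent groups over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture for the anticanonical height, with Peyre's constant, on every smooth equivariant compactification of a smooth connected unipotent group over a global function field. The group may be non-commutative and non-split, only left translations need extend, and nothing is assumed about the boundary or the characteristic. When the group is split or commutative, we also continue the height zeta function of every big line bundle past its abscissa of convergence, which gives a power-saving error term. The main new tool is a quantitative equidistribution theorem for polynomial families in adelic quotients of unipotent groups, valid in all positive characteristics.
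\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT,BM} predicts the growth of the number of rational points of bounded height on a variety with sufficiently positive anticanonical class. Peyre has given a formula for the leading constant, over number fields \cite{Pey1} and over global function fields \cite{Pey2}. Compactifications of unipotent groups form one of the large classes on which these predictions can be tested. Over number fields they were proved by Chambert-Loir and Tschinkel \cite{CLT} for vector groups, and by Shalika and Tschinkel \cite{ST} when translations on both sides extend to the compactification. Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} have recently obtained the asymptotic formula when only translations on one side extend.

In characteristic $p$ neither the exponential map nor resolution of singularities is available, unipotent groups need not be split, and boundary components need not be geometrically reduced. The closest earlier work is that of Alfaraj \cite[Theorems 1.4 and 1.8]{Alf}, who treats the forms of $\mathbb{G}_a^n$, that is, the commutative groups killed by $p$. He assumes that the geometrically reduced part of the boundary has strict normal crossings, imposes several arithmetic conditions on the other components, and restricts the poles of the characters in the Poisson formula.

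In this paper we drop all of these hypotheses, including the commutativity of the group. Our results can be summarised as follows.

\begin{thm}\label{thm:summary}
Let $G$ be a smooth connected unipotent group over a global function field, and let $X$ be a smooth projective compactification of $G$ to which left translations extend. Then the points of $G$ of given anticanonical height, averaged over a fixed period, satisfy the asymptotic formula of Manin and Peyre. If $G$ is split or commutative, then the height zeta function of every big line bundle continues meromorphically past its abscissa of convergence, where it has a pole of the predicted order.
\end{thm}

\subsection{Main theorem}
Let $F$ be a global function field of characteristic $p$ with constant field $\FF_q$ and ad\`ele ring $\ad$. For a place $v$ we write $F_v$, $\oo_v$, $\FF_v$ for the completion, its valuation ring and its residue field, and $q_v=q^{\deg v}=|\FF_v|$. Let $G$ be a smooth connected unipotent $F$-group of dimension $n\ge1$. Let $X$ be a smooth projective $F$-variety containing $G$ as a dense open subset, such that the action of $G$ on itself by left translations extends to $X$. Let $D_\alpha$, $\alpha\in\cA$, be the irreducible components of $D=X\setminus G$, and put $r=|\cA|$.

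The $D_\alpha$ form a basis of $\Pic(X)_{\mathbb{Q}}$, a class $\lambda=\sum\lambda_\alpha D_\alpha$ is big exactly when all $\lambda_\alpha$ are positive, and the anticanonical class is $\rho=\sum\rho_\alpha D_\alpha$ with integers $\rho_\alpha\geq1$ (Proposition \ref{prop:pic}). For big $\lambda\in\Pic(X)_{\mathbb{Q}}$ put
\[
a_\lambda=\max_\alpha \rho_\alpha/\lambda_\alpha,\qquad
\cA_\lambda=\{\alpha:\rho_\alpha=a_\lambda\lambda_\alpha\},\qquad b_\lambda=|\cA_\lambda|.
\]
As in \cite{Alf}, we give each $\mathcal{O}(D_\alpha)$ a smooth adelic $q$-metric: the local metrics are locally constant, take values in $q^{\ZZ}$, and come from a model at almost all places. If $\mathsf{s}_\alpha$ is the canonical section, we set
\[
H_\lambda(x)=\prod_v\prod_\alpha\|\mathsf{s}_\alpha(x)\|_v^{-\lambda_\alpha},\qquad
Z_\lambda(s)=\sum_{x\in G(F)}H_\lambda(x)^{-s}.
\]

\begin{thm}\label{thm:main}
Let $\lambda$ be big. Suppose that one of the following holds:
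\begin{enumerate}
\item[(a)] $D_\alpha$ is geometrically reduced for every $\alpha\in\cA_\lambda$, as is always the case when $G$ is split;
\item[(b)] $G$ is commutative.
\end{enumerate}
Then $Z_\lambda(s)$ converges absolutely for $\re(s)>a_\lambda$, and there are an integer $e\ge1$ and a real $\delta>0$ such that
\[
Z_\lambda(s)\prod_{\alpha\in\cA_\lambda}\bigl(1-q^{-e\lambda_\alpha(s-a_\lambda)}\bigr)
\]
extends holomorphically to $\re(s)>a_\lambda-\delta$. Moreover $c_\lambda=\lim_{s\to a_\lambda}(s-a_\lambda)^{b_\lambda}Z_\lambda(s)$ is positive.
\end{thm}

Let $\mathsf{N}(\lambda,M)$ be the number of $x\in G(F)$ with $H_\lambda(x)=q^M$.

\begin{cor}\label{cor:count}
In the situation of Theorem \ref{thm:main}, suppose that the $\lambda_\alpha$ are integers. There are $e\geq 1$, $\delta>0$ and polynomials $Q_i$, $i\in\ZZ/e\ZZ$, of degree at most $b_\lambda-1$, such that
\[
\mathsf{N}(\lambda,M)=q^{a_\lambda M}Q_{M\bmod e}(M)+O\bigl(q^{(a_\lambda-\delta)M}\bigr).
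\]
The mean of the $Q_i$ has leading term $c_\lambda(\log q)^{b_\lambda}M^{b_\lambda-1}/(b_\lambda-1)!$.
\end{cor}

\begin{rem}
Unlike \cite{Alf}, we do not list the poles on the line $\re(s)=a_\lambda$, because in our generality $\lambda$ and $\rho$ do not determine them. For example, both $\PP^1$ and the Weil restriction of $\PP^1$ from $\FF_{q^2}(t)$ to $\FF_q(t)$ have $\rho=2D$, but on the latter all standard anticanonical heights are powers of $q^4$.
\end{rem}

\subsection{The leading constant}
For the anticanonical class we need neither (a) nor (b). Let $\tau_X$ be Peyre's Tamagawa measure on $X(\ad)$, and let $\alpha^*(X)$ be the integral of $\exp(-\langle\rho,y\rangle)$ over the dual of the effective cone. For $\Omega\subset X(\ad)$ let $\mathsf{N}_\Omega(\rho,M)$ count the $x\in G(F)\cap\Omega$ with $H_\rho(x)=q^M$.

\begin{thm}\label{thm:peyre}
Let $G$ be any smooth connected unipotent group and $X$ as above. There is an integer $e\ge1$ such that, for every non-empty open and closed $\Omega\subset X(\ad)$,
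\[
\frac1e\sum_{j=0}^{e-1}q^{-j}\,\mathsf{N}_\Omega(\rho,M+j)\sim
\alpha^*(X)\,\tau_X(\Omega)\,\frac{(\log q)^r}{(r-1)!}\,q^MM^{r-1}\qquad(M\to\infty).
\]
In particular $(s-1)^rZ_\rho(s)\to\alpha^*(X)\tau_X(X(\ad))$ as $s\to1^+$.
\end{thm}

This is Peyre's constant, since $H^1(F,\Pic X_{F_s})=0$ and $X$ satisfies weak approximation (\S\ref{sec:pic}).

\begin{rem}
We have not been able to remove the alternative (a) or (b) from Theorem \ref{thm:main}. If $G$ is non-commutative and some $D_\alpha$ with $\alpha\in\cA_\lambda$ is not geometrically reduced, we prove Theorem \ref{thm:peyre} for $\lambda=\rho$, and for general $\lambda$ only that $Z_\lambda(s)\asymp(s-a_\lambda)^{-b_\lambda}$ as $s\to a_\lambda^+$ (Lemma \ref{lem:order}). What is missing near such a component is the polynomial parametrisation of \S\ref{sub:a}.
\end{rem}

\begin{exmp}
Smooth Schubert varieties and Bott--Samelson varieties of split reductive groups are one-sided compactifications of split unipotent groups. Theorem \ref{thm:main} applies to them and to their blow-ups in smooth invariant centres. For a non-split example, let $\Lambda$ be a non-commutative finite-dimensional local $F$-algebra with residue field $F^{1/p}$. Then $G=\Lambda^\times/\mathbb{G}_m$ is unipotent, and its complement in $\PP(\Lambda)$ is not geometrically reduced. Theorem \ref{thm:peyre} applies to the blow-up of $\PP(\Lambda)$ along the projectivisation of any proper left ideal.
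\end{exmp}

\subsection{Outline of the paper}
In \S\ref{sec:pic} we describe $\Pic(X)$ and compute the Tamagawa number of $G$, following \cite{Alf}. In \S\ref{sec:heights} we write $Z_\lambda$ as an adelic integral against a locally constant function on $G(\ad)/G(F)$, and bound the local integrals without resolving $D$. For a one-sided action this integral does not decompose into Euler products.

The substitute is the equidistribution theorem of \S\ref{sec:equi}, prepared in \S\ref{sec:graded} and \S\ref{sec:seq}. It plays the role that the theorem of Green and Tao \cite{GT} has for real nilmanifolds, and we borrow from that theory the factorisation of a polynomial sequence into a slowly varying and a rational part. Inseparability is handled by a covering built with the Cartier operator.

In \S\ref{sec:purity} we show that a function invariant under most transversal contacts with $D$ is constant, by smoothing combs as in \cite{GHS,Kol2}. The main theorems are proved in \S\ref{sec:proofs}. The proof of Theorem \ref{thm:peyre} uses a variance argument in the manner of K\'atai \cite{Kat}. Averaging over transversal contacts, and removing a central character by taking absolute values, are also the basis of the number field argument in \cite{TTT}.

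\section{The Picard group and weak approximation}\label{sec:pic}

Let $F_s\subset\bar F$ be a separable and an algebraic closure of $F$. Let $p_\alpha$ be the geometric multiplicity of $D_\alpha$, and $F_\alpha$ the separable closure of $F$ in $F(D_\alpha)$. Fix a non-zero invariant top form $\omega_G$ on $G$. The first proposition is proved in \cite[\S3]{Alf} for commutative groups, and the argument is the same in general.

\begin{prop}\label{prop:pic}
\begin{enumerate}
\item The group $\Pic(X_{F_s})=\Pic(X_{\bar F})$ is free on the reduced geometric components of $D$. Hence $\Pic(G_{F_s})\cong\bigoplus_\alpha\Ind_{F_\alpha}^F\ZZ/p_\alpha\ZZ$, the classes $D_\alpha/p_\alpha$ form a basis of $\Pic(X)$, and $|\Pic(G)|=\prod p_\alpha$.
\item The effective cone of $X$ is generated by the $D_\alpha$.
\item We have $-\operatorname{div}(\omega_G)=\sum\rho_\alpha D_\alpha$ with $\rho_\alpha\ge1$.
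\end{enumerate}
In particular $\alpha^*(X)=|\Pic(G)|^{-1}\prod\rho_\alpha^{-1}$, and $D$ is geometrically reduced if $G$ is split.
\end{prop}

\begin{proof}
The variety $G_{\bar F}$ is an affine space, which gives the basis of $\Pic(X_{\bar F})$. As $X_{\bar F}$ is smooth, projective and rational, $H^1(X,\mathcal{O}_X)=0$. So the Picard scheme is \'etale, and (1) follows because $X(F)\ne\emptyset$. By Borel's fixed point theorem every non-empty complete linear system on $X_{\bar F}$ has a member supported on $D$, which gives (2). The vector fields defined by $\Lie G$ are tangent to each reduced geometric component of $D$. The exterior product of a basis therefore vanishes along it, which gives (3).
\end{proof}

\begin{prop}\label{prop:wa}
The group $G$ satisfies weak approximation, and its Tamagawa number is $\tau(G)=|\Pic(G)|$.
\end{prop}

\begin{proof}
Let $G'$ be the maximal split subgroup of $G$. It is normal and $W=G/G'$ is wound \cite[Theorem B.3.4]{CGP}. Since $W$ is affine, $G\cong W\times G'$ as varieties. Thus $G$ and $W$ have the same Picard group over every extension of $F$ and the same Tamagawa number, and it suffices to treat $W$.

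The scheme of very free rational curves on $X$ through the identity is smooth and non-empty, and these curves cover a dense subset of $X$ \cite[II.3, IV.3]{Kol1}. Its $F_s$-points are dense. Hence $G_{F_s}$ is generated by finitely many rational curves, and $W_{F_s}$ is unirational. A unirational wound unipotent group over a field of degree of imperfection one is commutative \cite[Theorem 1.5]{Ros2}. So $W$ is commutative.

Since $\Pic(X\times X)=\Pic(X)^2$, the same holds for $G$ and for $W$, over $F$ and over $F_s$. Thus every line bundle $L$ on $W$ is primitive, that is, its pull-back under multiplication is $L\boxtimes L$. In particular $\operatorname{Ext}^1(W,\mathbb{G}_m)=\Pic(W)$, and translations act trivially on $\Pic(W_{F_s})$.

It follows that for every $W$-torsor $V$ the Galois module $\Pic(V_{F_s})$ is $\bigoplus\Ind_{F_\alpha}^F\ZZ/p_\alpha\ZZ$. It does not change on passing to a separable closure of $F_v$. The Brauer classes of $V$ that are constant at almost all places embed, modulo constants, into the group of classes in $H^1(F,\Pic V_{F_s})$ that vanish at almost all places. This group is zero by Shapiro's lemma and Chebotarev's theorem; see \cite[Lemmas 4.1 and 4.3]{Alf}. For torsors under commutative affine groups these Brauer classes give the only obstruction to the Hasse principle and to weak approximation \cite[\S3 and Theorem 4.5]{Don}. So $W$ has weak approximation and trivial Tate--Shafarevich group. Finally, $\tau(W)$ is the order of $\operatorname{Ext}^1(W,\mathbb{G}_m)$ divided by that of the Tate--Shafarevich group \cite[Theorem 1.1]{Ros1}.
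\end{proof}

\section{Heights and measures}\label{sec:heights}

\subsection{The height zeta function as an integral}
Fix a big class $\lambda$. Write $\|\mathsf{s}_\alpha\|_v=q^{-h_{\alpha,v}}$. Multiplying finitely many metrics by powers of $q$ does not affect the truth of our theorems, so we assume $h_{\alpha,v}\ge0$. Put $h_v=(h_{\alpha,v})_\alpha$ and $h=\sum_vh_v\colon G(\ad)\to\ZZ_{\ge0}^{\cA}$. For a vector $\bk$ let $|\bk|$ be the sum of its entries.

Embed $G$ in a group $\UT$ of upper unitriangular matrices. Choose a non-empty finite set of places $S$, with ring of $S$-integers $\oo_S$, such that everything spreads out over $B=\operatorname{Spec}\oo_S$. So we have a smooth projective model $\cX\to B$ which defines the metrics, and a smooth closed subgroup $\mathcal{G}\subset\UT_B$ acting on $\cX$, whose complement in $\cX$ is the closure $\cD=\bigcup\cD_\alpha$ of $D$. We enlarge $S$ whenever convenient.

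As $D_\alpha$ is $G$-stable, the function $h_v(gx)-h_v(x)$ extends to a locally constant function on $G(F_v)\times X(F_v)$. Hence $h$ is left invariant under a compact open subgroup $K=\prod K_v$ of $G(\ad)$, with $K_v=\mathcal{G}(\oo_v)$ for $v\notin S$.

Let $dg=\prod|\omega_G|_v$. The measure $\tau_v=H_{\rho,v}^{-1}|\omega_G|_v$ is the local Tamagawa measure of $X$. For $v\notin S$ it gives mass $q_v^{-nk}$ to each residue class of $\cX(\oo_v)$ modulo the $k$-th power of the maximal ideal, and mass $1$ to $K_v$. Put $\mu_v=H_{\lambda,v}^{-a_\lambda}|\omega_G|_v\le\tau_v$ and $\mu=\prod\mu_v$. The quotient $[G]=G(\ad)/G(F)$ is compact \cite[IV.1.3]{Oes}. For a locally constant function $\phi$ on $[G]$ and variables $\bT=(T_\alpha)_{\alpha\in\cA}$, define the power series
\[
I(\phi;\bT)=\int_{G(\ad)}\bT^{h(g)}\phi(g)\,d\mu(g).
\]
The function $\phi_K(g)=|K\cap gG(F)|/\vol(K)$ has mean value $1/\vol[G]$, and $\int f\phi_K\,dg=\sum_{x\in G(F)}f(x)$ for every left $K$-invariant $f\geq0$. Therefore
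\begin{equation}\label{eq:ZI}
Z_\lambda(s)=I(\phi_K;\bT(s)),\qquad T_\alpha(s)=q^{-\lambda_\alpha(s-a_\lambda)}.
\end{equation}
We use the norms $\|\sum c_\bk\bT^\bk\|_\delta=\sum|c_\bk|q^{\delta|\bk|}$.

\subsection{Local integrals}
Each $\cD_\alpha$ is an integral $\FF_q$-variety of dimension $n$. It is generically smooth over $\FF_q$, even if $D_\alpha$ is not geometrically reduced. Choose a dense open $\cD_\alpha^\circ\subset\cD_\alpha$ which is smooth over $\FF_q$ and is cut out by one equation $\varpi_\alpha$ in an affine open subset of $\cX$ meeting no other component. If $D_\alpha$ is geometrically reduced, take $\cD_\alpha^\circ$ smooth over $B$. For $v\notin S$ define the set of \emph{transversal contacts}
\[
Y_{\alpha,v}=\{g\in G(F_v): g\text{ reduces to a point of }\cD_\alpha^\circ,\ v(\varpi_\alpha(g))=1\},
\]
and put $m_{\alpha,v}=\tau_v(Y_{\alpha,v})$. On $Y_{\alpha,v}$ we have $\bT^{h_v}=T_\alpha^{\deg v}$. Let $r_\alpha(v)$ be the number of places of $F_\alpha$ of relative degree one above $v$.

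\begin{lem}\label{lem:local}
For all small $\delta_0>0$ the function $q^{\delta_0|h_v|}$ is $\mu_v$-integrable for every $v$. For $v\notin S$ its integral over the complement of $K_v\cup\bigcup_{\alpha\in\cA_\lambda}Y_{\alpha,v}$ is $O(q_v^{-1-\delta_0})$, and
\[
m_{\alpha,v}=r_\alpha(v)q_v^{-1}+O(q_v^{-3/2}).
\]
\end{lem}

\begin{proof}
The multiplicities of the fibres of $\cD$ at their points are bounded by some $d$. Let $v\notin S$ with $q_v>d$. By Weierstrass preparation, on each residue disc meeting $\cD$ the equation of $\cD$ is a unit times a monic polynomial of degree at most $d$ in a suitable coordinate. Its valuation is at least $k$ only within distance $q_v^{-k/d}$ of a root. There are $O(q_v^{n-1})$ such discs, so
\begin{equation}\label{eq:tail}
\tau_v\{|h_v|\ge k\deg v\}\ll q_v^{-k/d}.
\end{equation}
For the finitely many other places, \eqref{eq:tail} follows with a larger $d$ from Weierstrass preparation over $F_v$ and the compactness of $X(F_v)$. This proves integrability.

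Only $O(q_v^{n-2})$ residue discs reduce to $\cD\setminus\bigcup\cD_\alpha^\circ$. On a disc reducing to $\cD^\circ_\alpha$, the function $\varpi_\alpha$ divided by a uniformiser reduces to a non-zero affine function on $\FF_v^n$, because $\cD_\alpha^\circ$ is regular. So $v(\varpi_\alpha)=1$ outside a fraction at most $1/q_v$ of the disc. The formula for $m_{\alpha,v}$ now follows from the Lang--Weil estimates. We also see that the complement of $K_v\cup\bigcup_{\alpha\in\cA}Y_{\alpha,v}$ has $\tau_v$-measure $O(q_v^{-2})$. By \eqref{eq:tail} it contributes $O(q_v^{-3/2})$ to the integral when $\delta_0$ is small. For $\alpha\notin\cA_\lambda$ the set $Y_{\alpha,v}$ contributes $O(q_v^{-1+\delta_0+\rho_\alpha-a_\lambda\lambda_\alpha})$, which is also acceptable.
\end{proof}

\subsection{The constant function}
Let $\FF_{q^{n_\alpha}}$ be the constant field of $F_\alpha$. Then $Y_{\alpha,v}$ is empty unless $n_\alpha\mid\deg v$. The prime number theorem for $F_\alpha$ gives
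\begin{equation}\label{eq:pnt}
\sum_{\deg v=j}m_{\alpha,v}\sim n_\alpha/j\qquad(j\to\infty,\ n_\alpha\mid j).
\end{equation}
For $J\subset\cA_\lambda$ and a finite set $\Sigma\supset S$ put
\[
E_{J,\Sigma}=\prod_{v\notin\Sigma}\Bigl(1+\sum_{\alpha\in J}m_{\alpha,v}T_\alpha^{\deg v}\Bigr),\qquad
\nabla_J=\prod_{\alpha\in J}(1-T_\alpha^{n_\alpha}).
\]
We compare $E_{J,\Sigma}$ and $I(1;\bT)$ with the product of the zeta functions $\zeta_{F_\alpha}(s_\alpha)$, where $T_\alpha=q^{1-s_\alpha}$. By Lemma \ref{lem:local}, for $\delta_0$ small and $S$ large,
\begin{equation}\label{eq:euler}
\|\nabla_JE_{J,\Sigma}\|_{\delta_0}\ll2^{|\Sigma|},\qquad \|\nabla_{\cA_\lambda}I(1;\bT)\|_{\delta_0}<\infty,
\end{equation}
and the second series is positive at $\bT=\mathbf{1}$. The coefficients of $E_{J,\Sigma}$ are non-negative and at most those of $E_{J,S}$, so they are bounded uniformly in $\Sigma$.

If $g_F$ is the genus of $F$, then $\vol[G]=q^{n(g_F-1)}\tau(G)$, and by definition
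\[
\tau_X=q^{n(1-g_F)}\prod_\alpha\Res_{s=1}\zeta_{F_\alpha}(s)\cdot\prod_v\Bigl(\prod_\alpha\zeta_{F_\alpha,v}(1)^{-1}\Bigr)\tau_v .
\]
For $\lambda=\rho$ the same comparison, together with Propositions \ref{prop:pic} and \ref{prop:wa}, gives
\begin{equation}\label{eq:const}
\lim_{s\to1}(s-1)^r\,\frac{I(1;\bT(s))}{\vol[G]}=\frac{\tau_X(X(\ad))}{\tau(G)\prod\rho_\alpha}=\alpha^*(X)\,\tau_X(X(\ad)).
\end{equation}

\begin{lem}\label{lem:order}
For every $G$ and every big $\lambda$, the series $Z_\lambda(s)$ converges absolutely for $\re(s)>a_\lambda$, and $Z_\lambda(s)\asymp(s-a_\lambda)^{-b_\lambda}$ as $s\to a_\lambda^+$.
\end{lem}

\begin{proof}
Both statements hold for $I(1;\bT(s))$. The function $\phi_K$ is bounded, and a finite sum of its left translates is bounded below on $[G]$. A fixed left translation changes $h$ by a bounded amount. Now use \eqref{eq:ZI}.
\end{proof}

\subsection{Reduction to the rational function field}\label{sub:weil}
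Choose $t$ such that $F/\FF_q(t)$ is finite and separable. The Weil restriction of $X$ is a smooth equivariant compactification of that of $G$. Its boundary components are the norms of the $D_\alpha$, with the same $p_\alpha$, $\rho_\alpha$ and $n_\alpha$. With the norm metrics, $G(\ad)$, $G(F)$ and $h$ are unchanged.

From now on, except in the last paragraph of \S\ref{sec:proofs}, we therefore take $F=\FF_q(t)$ and $\infty\in S$. Put $A=\FF_q[t]$ and $A_m=\{a\in A:\deg a<m\}$, and let $\pi_v\in A$ be the prime of a finite place $v$. For $x\in F_\infty$ let $\|x\|$ be the distance from $x$ to $A$. Let $\psi=\prod\psi_v$ be the character of $\ad/F$ defined by the residues of $x\,dt$. For finite $v$ it is trivial on $\oo_v$ but not on $\pi_v^{-1}\oo_v$. The character $a\mapsto\psi_\infty(xa)$ is trivial on $A_m$ if and only if $\|x\|<q^{-m}$. We write $\EE$ for averages.

\section{Graded groups and polynomial families}\label{sec:graded}

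\subsection{Graded groups}
A \emph{graded group} is an affine space $U$ over $F$, with coordinates $x_i$ of positive integer weights $w_i$, and a group law for which the dilations $\Delta_c\colon(x_i)\mapsto(c^{w_i}x_i)$ are endomorphisms. The identity is the origin, and $x_i(gh)-x_i(g)-x_i(h)$ involves only coordinates of weight less than $w_i$. After rescaling the coordinates, we always assume that the law has coefficients in $A$. The group $\UT$ is an example. We give $[U]=U(\ad)/U(F)$ its invariant probability measure. By induction on the weight we have strong approximation in the following form:
\begin{equation}\label{eq:sa}
\text{if }\mathfrak{a}+F=\ad,\text{ then }U(\ad)=\{g:x_i(g)\in\mathfrak{a}\text{ for all }i\}\cdot U(F).
\end{equation}

For an effective divisor $\nn=\sum\nn_vv$, let $U(\nn)$ be the set of $g\in U(\ad)$ with $v(x_i(g))\ge\nn_v$ for all $i$ and $v$. A function on $[U]$ has \emph{conductor} $\nn$ if it is left invariant under $U(\nn)$. It has \emph{level at most} $N$ if it has a conductor of degree at most $N$; we always take $N\geq1$. Pull-back under a fixed homomorphism increases the level by $O(1)$. Replacing $\phi$ by $\phi(g\,\cdot)$ increases it by $O(1+N')$, where $N'$ is the total degree of the poles of the coordinates of $g$.

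\subsection{Families}
A \emph{parameter scheme} is a smooth connected affine $\oo_S$-scheme $\cP$ of finite type. For $v\notin S$ the set $\cP(\oo_v)$, if non-empty, carries a uniform probability measure.

\begin{lem}\label{lem:nv}
Fix a parameter scheme $\cP$ and a finite-dimensional subspace $V\subset\mathcal{O}(\cP_F)$ with a basis. Let $0\neq f\in V$ have coordinates whose polar divisors have degree at most $N$. Outside a set of places of total degree $O(N)$, the function $f$ is integral at $v$ and vanishes modulo $\pi_v$ on a fraction $O(1/q_v)$ of $\cP(\oo_v)$.
\end{lem}

\begin{proof}
Fix finitely many points of $\cP(F_s)$ such that no non-zero element of $V$ vanishes at all of them, and let $y_0$ be one with $f(y_0)\ne0$. Discard the poles of the coordinates of $f$, the zeros of the norm of $f(y_0)$, and a fixed finite set of places. At a remaining place, every geometric component of the fibre of $\cP$ contains the reduction of a conjugate of $y_0$. So $f$ vanishes identically on none of them, and the Lang--Weil estimates apply.
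\end{proof}

We need to extract $p$-th roots of parameters. Regard $\cP$ as a scheme over $\oo_S^{1/p}$ through $a\mapsto a^{1/p}$, and let $\cP'$ be its Weil restriction to $\oo_S$. This is again a parameter scheme. Since $1,t,\dots,t^{p-1}$ is a basis of $\oo_S$ over $\oo_S^p$, there is a morphism $\cP'\to\cP$ given in coordinates by $y=\sum_{i<p}t^iy_i^p$. It is bijective on $F_v$-points for all $v$, and a measure-preserving bijection on $\oo_v$-points for $v\notin S$. Every function on $\cP_F$ takes the form $\sum t^if_i^p$ on $\cP'_F$. We call replacing $\cP$ by $\cP'$ a \emph{root extraction}.

\begin{defn}
A \emph{family} $P$ in a graded group $U$ is a finite non-empty collection of morphisms $P_\alpha\colon\cP_{\alpha,F}\times\Aff^k\to U$ with $P_\alpha(y,0)=1$, where the $\cP_\alpha$ are parameter schemes. It is \emph{homogeneous} if $P_\alpha(y,cu)=\Delta_cP_\alpha(y,u)$. It is \emph{non-degenerate} if for every non-zero bi-invariant $1$-form $\eta$ on $U$ some $P_\alpha^*\eta$ is non-zero. Here and below we differentiate only with respect to $u\in\Aff^k$.
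\end{defn}

\begin{lem}\label{lem:cover}
Let $P$ be a homogeneous family in $U$. After finitely many root extractions, $P$ is the image of a non-degenerate homogeneous family under a homomorphism $U'\to U$, where the graded group $U'$ has no weight larger than the largest weight of $U$.
\end{lem}

\begin{proof}
Suppose that $P$ is degenerate. The bi-invariant forms killed by all $P_\alpha^*$ form a graded space. Let $\eta\ne0$ be a homogeneous element of least weight $j$. Bi-invariant forms are closed, and they are the forms whose pull-back under multiplication is $\mathrm{pr}_1^*\eta+\mathrm{pr}_2^*\eta$. Over $\bar F$ the Cartier operator commutes with pull-back and divides weights by $p$. It therefore sends $\eta$ to a bi-invariant form of smaller weight that is killed by every $P_\alpha(y,\cdot)^*$, hence to zero. So $\eta=df$ for a polynomial $f$ of weight $j$, which we may take over $F$. As $\eta$ does not vanish at the origin, $f$ can be used as one of the coordinates of weight $j$.

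The cocycle $f(gh)-f(g)-f(h)$ and the functions $f\circ P_\alpha$ have zero differential. If $p\nmid j$ they vanish, by homogeneity, and we replace $U$ by $\ker f$. If $p\mid j$, then after a root extraction we can write
\[
f(gh)-f(g)-f(h)=\sum_{i<p}t^ic_i(g,h)^p,\qquad f\circ P_\alpha=\sum_{i<p}t^iz_{\alpha,i}^p,
\]
with $c_i$ and $z_{\alpha,i}$ homogeneous of weight $j/p$. Such decompositions of polynomials over $F$ are unique, so each $c_i$ is a cocycle. Hence
\[
U'=\Bigl\{(g,z)\in U\times\Aff^p:f(g)=\sum t^iz_i^p\Bigr\},\qquad (g,z)(h,z')=(gh,z+z'+c(g,h)),
\]
is a graded group, and $(P_\alpha,z_\alpha)$ is a homogeneous lift of $P$. The coordinate $f$ of weight $j$ has been replaced by $p$ coordinates of weight $j/p$. In both cases $\sum w_i^2$ decreases, so the process stops.
\end{proof}

A \emph{word} in $P$ is a morphism $(u_1,\dots,u_j)\mapsto P_{\alpha_1}(y_1,u_1)\cdots P_{\alpha_j}(y_j,u_j)$ from $\Aff^{kj}$ to $U$, with $y_i\in\cP_{\alpha_i}(F_s)$.

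\begin{lem}\label{lem:word}
If $P$ is non-degenerate, some word in $P$ is generically smooth.
\end{lem}

\begin{proof}
We work over $\bar F$, and note that $\cP_\alpha(F_s)$ is Zariski dense. The irreducible sets $P_\alpha(y,\Aff^k)$ contain $1$, so they generate a closed connected subgroup $H$. As $U$ has finite exponent, $H$ is the image of a single word \cite[Proposition 2.2]{Bor}. If $H\ne U$, then, $U$ being unipotent, $H$ is killed by a non-zero homomorphism $f\colon U\to\mathbb{G}_a$. Taking $p$-th roots we may assume $df\ne0$, which contradicts non-degeneracy. So some word is surjective.

Consider the vectors $\Ad(g)\xi\in\Lie U$, where $g\in U$ and $\xi$ is a right-translated derivative of some $P_\alpha(y,\cdot)$. They span $\Lie U$. Otherwise their annihilator would contain a non-zero $U$-fixed vector, that is, a bi-invariant form killed by $P$. Choose a basis $\Ad(g_i)\xi_i$. Form a word containing the letters that give the $\xi_i$, each preceded by a surjective word. At a point where the product to the left of the $i$-th of these letters is $g_i$, and that letter has derivative $\xi_i$, the differential is surjective.
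\end{proof}

\section{Polynomial sequences in small characteristic}\label{sec:seq}

Fix $\ell\ge1$ and a graded group $U$ with largest weight $w$. Let $\Pi(U)$ be the group of polynomial maps $f\colon\Aff^\ell\to U$ with $\deg x_i(f)\le w_i$. It is a graded group, in which the coefficients of $x_i(f)$ have weight $w_i$. A \emph{box of length $m$} is a set $a_0+bA_m^\ell$ with $a_0\in A^\ell$ and $0\neq b\in A$.

\begin{lem}\label{lem:partition}
There is $c>0$ with the following property. Let $m$ be large, $\deg\nn\le cm$ and $f\in\Pi(U)(\ad)$. Then $A_m^\ell$ is a disjoint union of boxes $a_0+bA_{m'}^\ell$ with $m'\ge cm$, on each of which
\[
f(a_0+ba)=\kappa(a)\,x\,\gamma(a).
\]
Here $\gamma\in\Pi(U)(F)$, $x\in U(\ad)$, the map $\kappa\in\Pi(U)(\ad)$ is integral at all finite places, and $\kappa(a)\in U(\nn)$ for all $a\in A_{m'}^\ell$.
\end{lem}

\begin{proof}
We may multiply $f$ on the right by elements of $\Pi(U)(F)$. By \eqref{eq:sa} we can then assume that $f$ is integral at all finite places. This is preserved by substitutions $a\mapsto a_0+ba$ and by right multiplication by $\Pi(U)(A)$.

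We treat the coefficients of $f_\infty$ one at a time, taking the coordinates by increasing weight and the monomials of each coordinate by decreasing degree. Suppose that on a box of length $m_1$, identified with $A_{m_1}^\ell$, the constant terms treated so far have absolute value at most $1$, and the other coefficients treated so far have absolute value at most $q^{-(w+1)m_1}$.

Let $\beta$ be the next coefficient, belonging to a monomial of degree $j$. Suppose first that $j\ge1$, and put $m_2=\lfloor m_1/(w+1)^2\rfloor$. The condition $\|b^j\beta\|<q^{-(w+1)m_2}$ consists of $(w+1)m_2$ homogeneous equations of degree $j\leq w$ in the coefficients of $b$. By the Chevalley--Warning theorem it has a solution $b\ne0$ with $\deg b\le w(w+1)m_2$. Cut the box into cosets $a_0+bA_{m_2}^\ell$ and substitute. The treated non-constant coefficients are now at most $q^{-m_1}$, the treated constant terms are still at most $1$, and $\beta$ becomes $b^j\beta$ up to an error at most $q^{-m_1}$. Right multiplication by an element of $\Pi(U)(A)$ with one non-zero coefficient removes the integral part of this coefficient, and otherwise changes only coordinates of larger weight. If $j=0$ we perform only this last step.

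At the end we have boxes of length $m_*\gg m$, on which $f_\infty$ is integral and constant modulo $t^{-m_*}$. Cut them into residue classes modulo the finite part of $\nn$, substitute once more, and take $x=f(0)$ and $\kappa=f\cdot f(0)^{-1}$.
\end{proof}

Let $\pi_1,\pi_2\in A$ be distinct primes. For a function $\Phi$ on $A^\ell$ that is periodic modulo a power of $\pi_1\pi_2$, put
\[
\|\Phi\|_\square=\sup|\EE\,\zeta_1\zeta_2\Phi|,
\]
where $\zeta_i$ runs over the functions bounded by $1$ and periodic modulo a power of $\pi_i$, and the average is over a period. The next lemma is a weak form of Weyl's inequality which holds for all $p$. For much finer results on Weyl sums in small characteristic, see \cite{LLW,CGLLW}.

\begin{lem}\label{lem:weyl}
There is $C=C(q,\ell,w)$ with the following property. Let $|\Phi|\le1$ be periodic modulo $\pi_1^{i_1}\pi_2^{i_2}$, a polynomial of degree $d\geq1$. Let $z\in\ad[a_1,\dots,a_\ell]$ have degree at most $w$. If $m\ge Cd$, then
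\[
\bigl|\EE_{a\in A_m^\ell}\,\psi(z(a))\Phi(a)\bigr|\le\max(\|\Phi\|_\square,q^{-d}).
\]
\end{lem}

\begin{proof}
The \emph{bias} of an $F_\infty$-valued multi-additive form $\Lambda$ on finite $\FF_p$-spaces is $\EE\,\psi_\infty(\Lambda)$. It is the probability that the character in any one chosen variable is trivial. So it does not decrease when variables are restricted to subspaces. The bias of a sum of forms is at least the product of their biases \cite[Theorem 1.5]{Lov}.

As $\ad=F+F_\infty+\prod_{v\neq\infty}\oo_v$, we may assume that $z$ has coefficients in $F_\infty$. Each character $x\mapsto\psi_\infty(\beta x^p)$ has the form $\psi_\infty(\beta'x)$, so we may also assume that no non-constant monomial of $z$ is a $p$-th power. The \emph{digit degree} of a monomial is the sum of the base $p$ digits of its exponents; the last reduction does not increase it. We use induction on the largest digit degree $j$ in $z$, the case $j=0$ being clear.

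Suppose that the average exceeds $q^{-d}$, and let $\mathfrak{f}=\pi_1^{i_1}\pi_2^{i_2}$. Then $\psi_\infty(z)$ has average at least $q^{-d}$ in absolute value on some coset of $\mathfrak{f}A_{m-d}^\ell$. By $j$ applications of the Cauchy--Schwarz inequality, the $j$-th difference of $z$, a multi-additive form on $\mathfrak{f}A_{m-d}^\ell$, has bias $q^{-O(d)}$.

Fix a monomial of digit degree $j$, with coefficient $\beta$. Write it as $\prod_{i\le j}a_{l_i}^{p^{e_i}}$, where $e_1=0$ and no factor occurs $p$ times. Restrict the $i$-th argument of the form to the $l_i$-th axis. We obtain
\[
\Lambda(b_1,\dots,b_j)=\sum_{\mathbf{e}'}\beta_{\mathbf{e}'}\prod_ib_i^{p^{e'_i}},
\]
where each $\mathbf{e}'$ has a zero entry and $\beta_{\mathbf{e}}\in\FF_p^\times\beta$. The points $(t^{p^{e'_i}})_i$ are generic points of distinct curves in $\Aff^j_{\FF_p}$. So some polynomial over $\FF_p$ of bounded degree vanishes at all of them except the one for $\mathbf{e}$. The corresponding linear combination of the forms $\Lambda(t^{k_1}b_1,\dots,t^{k_j}b_j)$ is $c\beta\prod b_i^{p^{e_i}}$, with $0\ne c\in A$ of bounded degree. This form therefore has bias $q^{-O(d)}$ on $\mathfrak{f}A_{m_1}$, where $m_1=m-O(d)$.

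Restrict $b_2,\dots,b_j$ to $\mathfrak{f}A_{m_2}$, with $m_2=O(d)$ so large that the bias exceeds the probability that one of them is zero. For some non-zero $b_2,\dots,b_j$ the character in $b_1$ is then trivial. Hence $\|b\beta\|<q^{-m_1}$ for some $b\ne0$ of degree $O(d)$.

Apply this to every monomial of digit degree $j$ and use partial fractions. The part of $z$ of digit degree $j$ becomes $z_1+z_2+z_3+z_4$. Here $z_1,z_2,z_3$ have rational coefficients with denominators of degree $O(d)$, which are respectively a power of $\pi_1$, a power of $\pi_2$ and a polynomial $b'$ prime to $\pi_1\pi_2$. The coefficients of $z_4$ are at most $q^{-m/2}$. Absorb $\psi_\infty(z_1+z_2)$ into $\Phi$. This preserves $\|\Phi\|_\square$, and the period becomes a multiple of $\mathfrak{f}$ of degree $O(d)$.

Cut $A_m^\ell$ into boxes $a_0+b'A_{m'}^\ell$ with $m'=\lfloor m/8w\rfloor$. On each box $\psi_\infty(z_3)$ is constant, $\psi_\infty(z_4(b'a))=1$, and $z_4(a_0+b'a)-z_4(b'a)$ has digit degree less than $j$. The substitution preserves $\|\Phi\|_\square$. So the induction hypothesis applies to each box if $C$ is large.
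\end{proof}

\section{Equidistribution of polynomial families}\label{sec:equi}

Let $P$ be a family in $U$. A \emph{configuration} $\bd=(d_\alpha)$ is a collection of disjoint finite sets of places outside $S$, such that $\cP_\alpha(\oo_v)\ne\emptyset$ for $v\in d_\alpha$. Put $\deg d_\alpha=\sum_{v\in d_\alpha}\deg v$. Let $P(\bd)$ be the random element of $U(\ad)$ with component $P_\alpha(y_v,u_v)$ at $v\in d_\alpha$ and component $1$ elsewhere. Here the $y_v\in\cP_\alpha(\oo_v)$ and $u_v\in(\pi_v^{-1}\oo_v)^k$ are uniform and independent.

\begin{thm}\label{thm:equi}
Let $P$ be a homogeneous family in a graded group $U$. There are $c>0$ and a probability measure $\nu$ on $[U]$ such that
\[
\EE\,\phi(P(\bd))=\nu(\phi)+O(q^{-cR})
\]
whenever $\deg d_\alpha\ge R$ for all $\alpha$, and $|\phi|\le1$ has level at most $cR$. The measure $\nu$ is left invariant under all $P_\alpha(y,u)$ with $y\in\cP_\alpha(F_v)$ and $u\in F_v^k$, for every $v$. If $P$ is non-degenerate, $\nu$ is the invariant measure.
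\end{thm}

\begin{proof}
We use induction on the largest weight $w$, starting from the trivial group. By Lemma \ref{lem:cover} we may assume that $P$ is non-degenerate; in general $\nu$ is the image of the invariant measure on $[U']$. We may also assume that $R$ is large.

Let $Z\subset U$ be the central vector group on which the coordinates of weight less than $w$ vanish. Let $\phi$ have conductor $\nn$ of degree at most $N=cR$, and expand $\phi$ in characters of $Z(\ad)/Z(F)$. Each component is bounded by $1$ and has conductor $\nn$. The characters that occur are $\psi\circ\eta$ for linear forms $\eta$ on $Z$ whose coefficients have poles bounded by $\nn$. There are $q^{O(N)}$ of them. The image of $P$ in $U/Z$ is non-degenerate, so induction deals with $\eta=0$.

It remains to prove that $\EE\,\phi(P(\bd))\ll q^{-c'R}$ when $\phi(zx)=\psi(\eta(z))\phi(x)$ with $\eta\ne0$, where $c'>0$ is independent of $c$ for small $c$.

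Extend $\eta$ by zero on the smaller weights to a linear form on $\Lie U$, and view it also as a right invariant $1$-form. Let $v$ be a finite place outside $\nn$ and put $\pi=\pi_v$. If $\kappa\in U(\oo_v)$ has coordinates $\pi^{w-1}\xi$ with $\xi$ integral, then the coordinates of $\Delta_{1/\pi}\kappa$ of weight less than $w$ are integral. Hence
\begin{equation}\label{eq:eigen}
\phi\bigl((\Delta_{1/\pi}\kappa)\,x\bigr)=\psi_v(\eta(\xi)/\pi)\,\phi(x).
\end{equation}

\medskip
\emph{Case 1: $\eta$ is bi-invariant.} Then $P_\alpha^*\eta\ne0$ for some $\alpha$. Let $v\in d_\alpha$ be outside $\nn$ and such that $P_\alpha$ is integral at $v$. Write $u_v=b/\pi$, so that $P_\alpha(y,u_v)=\Delta_{1/\pi}P_\alpha(y,b)$. By \eqref{eq:eigen} and Taylor's formula, replacing $b$ by $b+\pi^{w-1}b'$ multiplies $\phi(P(\bd))$ by $\psi_v((P_\alpha^*\eta)_{y,b}(b')/\pi)$. For $w=1$ this holds because $P_\alpha$ is linear in $b$.

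Averaging over $b'\in\oo_v^k$ gives zero unless $(P^*_\alpha\eta)_{y,b}\equiv0\bmod\pi$. By Lemma \ref{lem:nv} this congruence has probability $O(1/q_v)$, outside a set of places of total degree $O(N)$. The places are independent, and $O(1/q_v)\le q_v^{-1/2}$ with boundedly many exceptions. So $\EE\,\phi(P(\bd))\ll q^{-R/2+O(N)}$, as required.

\medskip
\emph{Case 2: $\eta$ is not bi-invariant.} Then $w\geq 2$. We shall choose constants $1\gg c_1\gg c_2\gg c_3\gg c$, each small in terms of the previous ones. By Lemma \ref{lem:word}, fix a generically smooth word $\omega\colon\Aff^\ell\to U$. Its parameters $y_i$ are defined over a finite Galois extension $L/F$.

\emph{Step 1: a maximal function.} Put $m=\lfloor c_1R\rfloor$. For $f\in\Pi(U)(\ad)$ let
\[
\mathcal{M}(f)=\sup_z\bigl|\EE_{a\in A_m^\ell}\,\psi(z(a))\phi(f(a))\bigr|,
\]
where $z$ runs over the adelic polynomials of degree at most $w$. This function is invariant under $\Pi(Z)(\ad)$ and right invariant under $\Pi(U)(F)$. So it is a function on $[\Pi(U/Z)]$, and it has conductor $\nn+wm\cdot\infty$.

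Define a homogeneous family $\hat P$ in $\Pi(U)$ by
\[
\hat P_\alpha(y;u,\Lambda)\colon a\mapsto P_\alpha(y,u+\Lambda a),
\]
where $\Lambda$ is a $k\times\ell$ matrix of new variables. For each $a\in A^\ell$ the element $\hat P(\bd)(a)$ has the same law as $P(\bd)$. Therefore $|\EE\,\phi(P(\bd))|\le\EE\,\mathcal{M}(\hat P(\bd))$. The weights of $\Pi(U/Z)$ are less than $w$. By induction, for $c_1$ small,
\[
|\EE\,\phi(P(\bd))|\le\hat\nu(\mathcal{M})+O(q^{-c_1R}),
\]
where $\hat\nu$ is the measure attached to the image of $\hat P$ in $\Pi(U/Z)$.

\emph{Step 2: two auxiliary places.} Choose $v_1$ and $v_2$ independently and uniformly among the places split completely in $L$ of fixed degrees $c_2R+O(1)$ and $c_3R+O(1)$. We take these degrees divisible by the degree of the constant field of $L$, so there are $\gg q^{c_3R/2}$ choices for each place. Write $\pi_i=\pi_{v_i}$ and embed $L$ in $F_{v_i}$. The elements
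\[
\omega_1=\Delta_{\pi_1^{-2}}\circ\omega\in\Pi(U)(F_{v_1}),\qquad
\omega_2=\Delta_{\pi_2^{-1}}\circ\omega\in\Pi(U)(F_{v_2})
\]
are products of values of $\hat P$, so they preserve $\hat\nu$. It is thus enough to show that, for every fixed $f\in\Pi(U)(\ad)$,
\begin{equation}\label{eq:goal}
\EE_{v_1,v_2}\,\mathcal{M}(\omega_1\omega_2f)\ll q^{-c_3R/4}.
\end{equation}

Apply Lemma \ref{lem:partition} to $f$. The partition does not depend on $v_1,v_2$. Fix one of its boxes $a_0+bA_{m'}^\ell$, and note that $\deg b<m$. With $O(R)$ exceptions for each $v_i$, the following hold:
\begin{itemize}
\item $v_i$ divides neither $b$ nor $\nn$;
\item $\omega$ is integral at $v_i$ with generically smooth reduction;
\item the morphism $g\mapsto\eta\circ\Ad(g)$ is non-constant modulo $\pi_i$.
\end{itemize}
The exceptions have probability $O(Rq^{-c_3R/2})$ and may be ignored. On the box we have
\[
\phi\bigl((\omega_1\omega_2f)(a_0+ba)\bigr)=\phi(g_1(a)g_2(a)x)=:\Phi(a),\qquad g_i(a)=\omega_i(a_0+ba)\kappa_{v_i}(a),
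\]
because the other components of $\kappa(a)$ fix $\phi$. Moreover $g_1=\Delta_{\pi_1^{-2}}\circ\Omega_1$ and $g_2=\Delta_{\pi_2^{-1}}\circ\Omega_2$, where $\Omega_i$ is a polynomial map over $\oo_{v_i}$ congruent to $\omega(a_0+ba)$ modulo $\pi_i$. In particular $\Phi$ is periodic modulo $\pi_1^{2w}\pi_2^w$. For $c_2$ small, Lemma \ref{lem:weyl} reduces \eqref{eq:goal} to the bound $\|\Phi\|_\square\ll q_{v_2}^{-1/2}$.

\emph{Step 3: the bilinear estimate.} Let $\zeta_1,\zeta_2$ be as in the definition of $\|\Phi\|_\square$. By the Chinese remainder theorem,
\[
|\EE\,\zeta_1\zeta_2\Phi|\le\int_{\oo_{v_1}^\ell}|\phi'(g_1(a)x)|\,da,\qquad
\phi'=\int_{\oo_{v_2}^\ell}\zeta_2(a)\,\phi(g_2(a)\,\cdot)\,da.
\]
The function $\phi(g_2(a)\,\cdot)$ satisfies \eqref{eq:eigen} at $v_2$ with $\eta$ replaced by $\eta\circ\Ad(\Omega_2(a))$. Two such functions are orthogonal in $L^2[U]$ unless these linear forms agree modulo $\pi_2$. The reduction of $a\mapsto\eta\circ\Ad(\Omega_2(a))$ is a non-constant polynomial map of bounded degree, so they agree with probability $O(1/q_{v_2})$. Hence $\|\phi'\|_2\ll q_{v_2}^{-1/2}$.

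The function $|\phi'|$ has a conductor prime to $v_1$, of degree $O(N+\deg v_2)\le\deg v_1$. Average it over the group $\mathcal{B}=\Delta_{1/\pi_1}U(\oo_{v_1})$, which contains all points with coordinates in $\pi_1^{-1}\oo_{v_1}$. By \eqref{eq:sa} and Riemann--Roch the result is a constant function, necessarily $\|\phi'\|_1$.

On all but a fraction $O(1/q_{v_1})$ of the residue classes of $\oo_{v_1}^\ell$, the map $\Omega_1$ is smooth. It sends the uniform measure on such a class to the uniform measure on a residue class of $U(\oo_{v_1})$, which is left invariant under $\Delta_{\pi_1}U(\oo_{v_1})$. The image under $g_1$ is then $\mathcal{B}$-invariant. Therefore
\[
\int|\phi'(g_1(a)x)|\,da\le\|\phi'\|_1+O(1/q_{v_1})\ll q_{v_2}^{-1/2}.
\]
This proves \eqref{eq:goal} and the theorem.
\end{proof}

\begin{cor}\label{cor:equi}
The estimate of Theorem \ref{thm:equi} holds, with a suitable probability measure $\nu$, for every family $P$ in $\UT$.
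\end{cor}

\begin{proof}
Let $d$ bound the degrees in $u$ of the entries of $P$. Consider the unitriangular matrices of polynomials in a variable $\xi$ that equal $1$ at $\xi=0$ and whose $(i,j)$ entry has degree at most $d(j-i)$. They form a graded group, in which the coefficients of $\xi^m$ have weight $m$. The matrices $P_\alpha(y,\xi u)$ form a homogeneous family in it. Evaluation at $\xi=1$ is a homomorphism to $\UT$ taking this family to $P$.
\end{proof}

\section{Functions invariant under transversal contacts}\label{sec:purity}

In this section $G$ is arbitrary. Fix a large integer $l$. An $l$-jet of $\cX\to B$ is a point $\theta$ of $B$ together with a section modulo $(t-\theta)^{l+1}$. Let $\cY_\alpha$ be the variety of $l$-jets that meet $\cD_\alpha^\circ$ with multiplicity one. It is a dense open subset of an iterated affine bundle over $\cD_\alpha^\circ$. So it is smooth and connected over $\FF_q$, of dimension $n(l+1)$. The jets that meet $\cD$ but lie in no $\cY_\alpha$ have codimension at least two among all jets.

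The set $Y_{\alpha,v}$ consists of the points of $\cX(\oo_v)$ whose jet lies in $\cY_\alpha$. The matrix entries of $g\in Y_{\alpha,v}$ have poles of bounded order. So for $l$ large, independently of $v$, the coset $K_vg$ depends only on the jet of $g$.

Call a set of positive integers \emph{sparse} if its reciprocals have finite sum. Write $c_j\rightsquigarrow c$ if $\{j:|c_j-c|>\epsilon\}$ is sparse for every $\epsilon>0$. Let $Y_{\alpha}(j)$ be the disjoint union of the $Y_{\alpha,v}$ with $\deg v=j$. When it is non-empty, give it the probability measure proportional to the $\tau_v$.

\begin{prop}\label{prop:purity}
Let $\phi$ be a locally constant function on $[G]$. Let $\beta_{\alpha,j}$ be the measure of the set of $g\in Y_{\alpha}(j)$ with $\phi(g\,\cdot)\ne\phi$. If $\beta_{\alpha,j}\rightsquigarrow0$ for every $\alpha\in\cA$, then $\phi$ is constant.
\end{prop}

\begin{proof}
Choose $\nn$ such that $K=G(\ad)\cap\UT(\nn)$ fixes $\phi$. Let $x\in G(\ad)$; we show that $\phi(x)=\phi(1)$. After enlarging $S$ we may assume that $\nn$ is supported on $S$ and that $x_v=1$ for $v\notin S$. By Proposition \ref{prop:wa} there is $\gamma_0\in G(F)$ with $\gamma_0\in K_vx_v$ for all $v\in S$. We shall deform $\gamma_0$, over a constant field extension of degree prime to $p$, so that all its contacts with $\cD$ fix $\phi$.

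\emph{Step 1: a model.} Extend $\cX$ to a projective model over $\PP^1$, and repeatedly blow up the points of the section $\gamma_0$ above $S$. By N\'eron's smoothening process \cite[\S3.1--3.3]{BLR}, the model eventually becomes smooth along $\gamma_0$. Each further blow-up divides local coordinates vanishing on $\gamma_0$ by a uniformiser. So the entries of $g\gamma_0^{-1}-1$, as functions of $g\in G$, eventually become regular and divisible by $\nn$ near these points.

After deleting closed subsets of the fibres over $S$, we get a smooth quasi-projective $\cX'\to\PP^1$ containing $\cX$ and $\gamma_0$, in which $\cD$ is closed. Every section $\gamma$ of $\cX'$, over any constant field extension, satisfies $\gamma\gamma_0^{-1}\equiv1\bmod\nn$ at the places above $S$.

\emph{Step 2: a comb.} Let $C\subset\cX'\times\PP^1$ be the section $(\gamma_0,0)$, with normal bundle $\cN$. The variety $G$ becomes an affine space, with origin $1$, over a finite purely inseparable extension of $F$. Reduction therefore identifies $\mathcal{G}_{\FF_v}$ with $\Aff^n$ for almost all $v$. For such $v$ consider the curves $u\mapsto(\gamma_0(v)c(u),u)$ in the fibre over $v$, where $c$ parametrises a coordinate axis or is constantly $1$. We call their closures \emph{teeth}. They are smooth rational curves of bounded intersection number with $\cD$, and their tangent directions at $u=0$ span the fibre of $\cN$. Their normal bundles are generically globally generated, thanks to the action of $\mathcal{G}$, and hence globally generated.

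Let $Q$ be a large integer. The space $H^0(C,\cN^\vee(Q))$ has dimension $O(Q)$, and a non-zero element has $O(Q)$ zeros. So we can successively choose $O(Q)$ teeth, over distinct places of degree $O(\log Q)$, such that no non-zero element annihilates all their tangent directions. Let $C^*$ be the union of $C$ and these teeth, and $\cN^*$ its normal bundle.

The dual of $\cN^*|_C$ is the subsheaf of $\cN^\vee$ that annihilates the chosen directions \cite[Lemma 2.6]{GHS}. So all summands of $\cN^*|_C$ have degree greater than $Q$. On each tooth $\cN^*$ is globally generated. It follows that $H^1(C^*,\cN^*)=H^1(C^*,\cN^*(-Q))=0$, where the twist comes from the base, and that sections of $\cN^*|_C$ extend to $C^*$. Hence the Hilbert scheme is smooth at the $\FF_q$-point $C^*$. A general deformation smooths all the nodes, so it is a section, and its normal bundle twisted by $-Q$ has no $H^1$.

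The connected components of the finite scheme $C^*\cap(\cD\times\PP^1)$ have degree at most $k_0=O(\log Q)$ over $\FF_q$. Fix $Q$ so large that $Q\ge k_0(l+1)$. By Hensel's lemma there is a connected \'etale neighbourhood $\mathcal{H}$ of $C^*$, with an $\FF_q$-point above $C^*$, over which the intersection of the universal curve with $\cD\times\PP^1$ is a disjoint union of finite flat schemes of degree at most $k_0$. Being smooth and connected with a rational point, $\mathcal{H}$ is geometrically irreducible.

Shrink $\mathcal{H}$ so that it parametrises only sections with the above vanishing. Taking $l$-jets at $k\le k_0$ distinct points is then a smooth map on $\mathcal{H}$. In particular the jet map from $\mathcal{H}\times B$ is smooth. After shrinking again, our sections therefore meet $\cD$ only in jets that belong to some $\cY_\alpha$.

\emph{Step 3: a section with good contacts.} Let $m$ be prime to $p$ and put $F_m=\FF_{q^m}(t)$. A point of $\mathcal{H}(\FF_{q^m})$ gives an element $\gamma\in G(F_m)$. Each place of $F_m$ at which $\gamma$ meets $\cD$ has some degree $k\le k_0$ over $\FF_{q^m}$, and gives a jet $y\in\cY_\alpha(\FF_{q^{mk}})$. Call $y$ \emph{good} if the place $v$ of $F$ below it has degree $mk$, and the elements of $Y_{\alpha,v}$ with jet $y$ fix $\phi$. In that case $v$ splits completely in $F_m$.

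The number of $y\in\cY_\alpha(\FF_{q^{mk}})$ that are not good is $O((\beta_{\alpha,mk}+q^{-m/2})q^{mkn(l+1)})$. Prescribing $y$, and with it its $k$ conjugates, cuts out a subvariety of $\mathcal{H}$ of codimension $kn(l+1)$ and bounded degree. By the Lang--Weil estimates, the fraction of $\mathcal{H}(\FF_{q^m})$ having a jet that is not good is
\[
O\Bigl(q^{-m/2}+\sum_\alpha\sum_{k\le k_0}\beta_{\alpha,mk}\Bigr).
\]
The integers prime to $p$ are not sparse. So for a suitable large $m$ there is a $\gamma$ all of whose jets on $\cD$ are good.

\emph{Step 4: descent.} Let $\Sigma$ be the set of places of $F$ below these jets. For $v\in\Sigma$ let $H_v$ be the stabiliser of $\phi$ in $G(F_v)$. Let $H'\subset G(\ad_{F_m})$ be the product of a copy of $H_v$ at each place above each $v\in\Sigma$, and of the congruence subgroups of level $\nn$ at all other places. It is stable under $\operatorname{Gal}(F_m/F)$, and its subgroup $H$ of invariants fixes $\phi$.

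By construction $x=\kappa\gamma$ with $\kappa\in H'$. Then $\sigma\mapsto\kappa^{-1}\sigma(\kappa)=\gamma\sigma(\gamma)^{-1}$ is a cocycle with values in $H'\cap G(F_m)$. This group is nilpotent of $p$-power exponent, and $p\nmid m$. By induction along its upper central series, the cocycle is a coboundary. So we can change $\kappa$ and $\gamma$ to make both invariant. Thus $x\in H\,G(F)$ and $\phi(x)=\phi(1)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

By \eqref{eq:ZI} and Lemma \ref{lem:order}, Theorem \ref{thm:main} follows once we find, for each locally constant $\phi$ on $[G]$, an integer $e\geq1$ and a real $\delta>0$ with
\begin{equation}\label{eq:target}
\Bigl\|I(\phi;\bT)\prod_{\alpha\in\cA_\lambda}(1-T_\alpha^e)\Bigr\|_\delta<\infty .
\end{equation}
Corollary \ref{cor:count} then follows from Cauchy's formula in the variable $q^{-s}$.

\subsection{Proof of Theorem \ref{thm:main} in case (a)}\label{sub:a}
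Extend $\phi$ from the closed subset $[G]$ to a locally constant function on $[\UT]$. We may assume that $|\phi|\le1$ and that $S$ contains the support of a conductor.

Let $\alpha\in\cA_\lambda$. Then $\cP_\alpha=\cD_\alpha^\circ=\operatorname{Spec}\mathcal{R}$ is a parameter scheme. As it is smooth over $B$, the completion of $\cX$ along it has the ring of functions $\mathcal{R}[[\varpi_\alpha]]$, as an $\oo_S$-algebra. This gives a point of $\UT(\mathcal{R}((\varpi_\alpha)))$. Removing polar parts one superdiagonal at a time, we write this point as
\[
\kappa\cdot P_\alpha(1/\varpi_\alpha),\qquad \kappa\in\UT(\mathcal{R}[[\varpi_\alpha]]),\quad P_\alpha\in\UT(\mathcal{R}[u]),\quad P_\alpha(0)=1 .
\]
Thus $P=(P_\alpha)_{\alpha\in\cA_\lambda}$ is a family in $\UT$.

The points of $Y_{\alpha,v}$ correspond, compatibly with the measures, to pairs $(y,\varpi)\in\cP_\alpha(\oo_v)\times\pi_v\oo_v^\times$. So on $\UT(\oo_v)\backslash\UT(F_v)$ the restriction of $\mu_v$ to $Y_{\alpha,v}$ is $m_{\alpha,v}$ times the law of $P_\alpha(y,u)$, with $u$ uniform in $\pi_v^{-1}\oo_v^\times$. Letting $u$ range over $\pi_v^{-1}\oo_v$ instead changes this measure by $O(q_v^{-2})$ in total variation. Let $\sigma_{\alpha,v}$ be the law after this change, and let $\sigma_0$ be the point mass at $1$. On left $\UT(\oo_v)$-invariant functions we get, for $v\notin S$,
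\[
\bT^{h_v}\mu_v=\sigma_0+\sum_{\alpha\in\cA_\lambda}m_{\alpha,v}T_\alpha^{\deg v}\sigma_{\alpha,v}+\mathcal{E}_v,\qquad
\mathcal{E}_v=\sum_{|\bk|\ge\deg v}\bT^\bk\mathcal{E}_{v,\bk}.
\]
Here the $\mathcal{E}_{v,\bk}$ are signed measures, and $\|\mathcal{E}_v\|_{\delta_0}\ll q_v^{-1-\delta_0}$ by Lemma \ref{lem:local}. For $v\in S$ put $\mathcal{E}_v=\bT^{h_v}\mu_v$. For finite $\Sigma\supset S$ write $\prod_{v\in\Sigma}\mathcal{E}_v=\sum\bT^\bk\mathcal{E}_{\Sigma,\bk}$. Multiplying out gives
\begin{equation}\label{eq:expand}
I(\phi;\bT)=\sum_{\Sigma,\bk}\bT^\bk\int W_\Sigma(\phi(g\,\cdot))\,d\mathcal{E}_{\Sigma,\bk}(g),\qquad
\sum_{\Sigma,\bk}q^{\delta_0|\bk|}\|\mathcal{E}_{\Sigma,\bk}\|<\infty,
\end{equation}
where
\[
W_\Sigma(\phi')=\sum_{\bd}m(\bd)\,\EE\,\phi'(P(\bd))\prod_\alpha T_\alpha^{\deg d_\alpha},\qquad m(\bd)=\prod_\alpha\prod_{v\in d_\alpha}m_{\alpha,v},
\]
and $\bd$ runs over the configurations disjoint from $\Sigma$. On the support of $\mathcal{E}_{\Sigma,\bk}$ the poles of $g$ have total degree $O(|\bk|+1)$. Hence the level of $\phi(g\,\cdot)$ is $O(|\bk|+1)$, and so is $|\Sigma|$.

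\begin{lem}\label{lem:coeff}
There is $c>0$ with the following property. Let $|\phi'|\le1$ have level at most $N$, and let $|\Sigma|\le N$. Then the coefficient of $\bT^\bm$ in $\nabla_{\cA_\lambda}W_\Sigma(\phi')$ is $O(1)$, and it is $O(q^{-c|\bm|})$ if $N\le c|\bm|$.
\end{lem}

\begin{proof}
The first bound holds because the coefficients of $E_{\cA_\lambda,\Sigma}$ are bounded. For the second, fix a small $\epsilon>0$, take $c$ small in terms of $\epsilon$, and let $M=\max m_\alpha$. For some $R\in\{M,\epsilon M,\dots,\epsilon^{r-1}M\}$ no $m_\alpha$ lies in $[\epsilon R,R)$. Put $J=\{\alpha:m_\alpha\ge R\}$, a non-empty set. We have $R\gg|\bm|$ and $N\le\epsilon R$.

The configurations that contribute have $\deg d_\alpha\in\{m_\alpha,m_\alpha-n_\alpha\}$. Split each as $(\bd_J,\bd')$. For every value $g'$ of $P(\bd')$, the function $\phi'(g'\,\cdot)$ has level $O(\epsilon R)$. Apply Corollary \ref{cor:equi} to the family $(P_\alpha)_{\alpha\in J}$. For $\epsilon$ small it gives
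\[
\EE\,\phi'(P(\bd))=\Lambda(\bd')+O(q^{-c'R}),
\]
where $c'>0$, and $\Lambda(\bd')$ is bounded by $1$ and independent of $\bd_J$. The errors contribute $O(q^{-c'R})$ in total.

In the main term fix $\bd'$. The signed sum of $m(\bd_J)$ over $\bd_J$ is a coefficient of $\nabla_JE_{J,\Sigma\cup\bd'}$, of total degree at least $R$. By \eqref{eq:euler} it is $O(2^{(r+1)\epsilon R}q^{-\delta_0R})$, which is $O(q^{-\delta_0R/2})$ for $\epsilon$ small. The sum of $m(\bd')$ over the contributing $\bd'$ is $O(1)$, and the lemma follows.
\end{proof}

For $0<\delta<c$ the lemma gives $\|\nabla_{\cA_\lambda}W_\Sigma(\phi')\|_\delta\ll_\delta q^{2\delta N/c}$. Insert this into \eqref{eq:expand} with $N=O(|\bk|+1)$. For $\delta$ small we obtain \eqref{eq:target}, with $e=\prod n_\alpha$. \qed

\subsection{Proof of Theorem \ref{thm:main} in case (b)}
Now $\phi$ is a finite linear combination of characters of $[G]$, so it suffices to treat one character $\chi$. Embed $G$ in $\Gamma_F$, where $\Gamma$ is a product of groups of truncated Witt vectors over $\FF_q$ \cite[V, \S1, 2.5]{DG}. Extend $\chi$ to $\Gamma(\ad)/\Gamma(F)$. On $\prod\Gamma(\oo_v)$ it factors through reduction modulo an effective divisor $\nn$, which we may assume supported on $S$. So it defines a character $\chi_\nn$ of $\Gamma_\nn(\FF_q)$, where $\Gamma_\nn$ is the connected commutative $\FF_q$-group of maps $\nn\to\Gamma$.

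A point of $\Gamma$ over Laurent series in $t-\theta$ is uniquely $g_++g_-$, where $g_+$ is integral and the coordinates of $g_-$ are polynomials in $(t-\theta)^{-1}$ without constant term. For arcs with jet in $\cY_\alpha$, and $l$ large, the coefficients of $g_-$ are regular functions on $\cY_\alpha$. Restricting $g_-$ to $\nn$ defines a morphism $\iota\colon\cY_\alpha\to\Gamma_\nn$.

Let $g\in Y_{\alpha,v}$ have jet $y\in\cY_\alpha(\FF_v)$. The sum $\gamma$ of the conjugates of $g_-$ lies in $\Gamma(F)$. The ad\`ele $g-\gamma$ is everywhere integral and equals $-\gamma$ at $S$. Hence
\[
\chi(g)=\chi_\nn\bigl(\Tr_{\FF_v/\FF_q}\iota(y)\bigr)^{-1}.
\]
By the Lang isogeny, the right-hand side is the trace function of a rank one local system of finite order on $\cY_\alpha$. This variety is smooth and connected, with $n_\alpha$ geometric components. The Lang--Weil estimates give
\[
\sum_{\deg v=j}\int_{Y_{\alpha,v}}\chi\,d\tau_v=\frac1j\sum_{\zeta\in Z_\alpha}\zeta^j+O(q^{-j/2}).
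\]
Here $Z_\alpha$ is empty if the local system is geometrically non-constant, and otherwise consists of the $n_\alpha$-th roots of some root of unity.

The series $I(\chi;\bT)$ is an Euler product. By Lemma \ref{lem:local} and the last display, it equals $\prod_{\alpha\in\cA_\lambda}\prod_{\zeta\in Z_\alpha}(1-\zeta T_\alpha)^{-1}$ times a series of finite $\|\cdot\|_{\delta_0}$-norm. This proves \eqref{eq:target}. \qed

\subsection{Proof of Theorem \ref{thm:peyre}}
Take $\lambda=\rho$, so that $\mu_v=\tau_v$, and put $\hh=\log_qH_\rho$. Let $p^b$ be the exponent of $G$, and put $e=p^b\prod_\alpha\rho_\alpha n_\alpha$.

For a finite set of places $\Sigma$, regard $\tau^\Sigma=\prod_{v\notin\Sigma}\tau_v$ as a measure on the ad\`eles with trivial components in $\Sigma$. Let $\bar\tau_\Sigma$ be the probability measure proportional to $\prod_{v\in\Sigma}\tau_v$. By \eqref{eq:euler} and its proof,
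\[
\tau^\Sigma\{M\le\hh<M+e\}\sim C_\Sigma M^{r-1},\qquad C_\Sigma=C_\emptyset\prod_{v\in\Sigma}\tau_v(G(F_v))^{-1}>0 .
\]
Let $\nu_M^\Sigma$ be the image in $[G]$ of the restriction of $\tau^\Sigma$ to $\{\hh=M\}$, divided by $C_\Sigma(1+|M|)^{r-1}$.

\begin{prop}\label{prop:limit}
For every $\Sigma$, the measures $\sum_{j=0}^{e-1}\nu^\Sigma_{M+j}$ converge weakly to the invariant probability measure on $[G]$ as $M\to\infty$.
\end{prop}

\begin{proof}
Pass to any subsequence of $M$ along which $\nu_{M+i}^\Sigma$ converges for all $i\in\ZZ$ and all $\Sigma$. From now on $\nu_i^\Sigma$ denotes the limit. For $\Sigma\subset\Sigma'$, dominated convergence gives
\begin{equation}\label{eq:harm}
\nu_i^\Sigma(\phi)=\int\nu^{\Sigma'}_{i-\hh(g)}(\phi(g\,\cdot))\,d\bar\tau_{\Sigma'\setminus\Sigma}(g).
\end{equation}
Let $G=G_0\supset G_1\supset\cdots$ be the lower central series. We prove by induction on $k$ that $\sum_{j<e}\nu^\Sigma_{i+j}(\phi)=\int\phi$, for all $i$ and $\Sigma$ and all locally constant $\phi$ that are left invariant under $G_k(\ad)$. This is clear for $k=0$. Assume it for $k$.

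\emph{Step 1: eigenfunctions.} For a compact open subgroup $K=\prod K_v$, let $V$ be the finite-dimensional space of functions on $[G]$ that are invariant under $K$ and $G_{k+1}(\ad)$. For $g\in G(F_v)$ let $C(g)\phi$ be the orthogonal projection of $\phi(g\,\cdot)$ to $V$, that is, its average under $K_v$. Operators at different places commute, and $C(g)^*=C(g^{-1})$. The algebra generated by those with $\deg v\ge j$ is independent of $j$ for $j$ large. It then commutes with every $C(g)$, so it is commutative. The group $G_k(\ad)$ acts on $V$ and commutes with all translations.

We may therefore assume that $\|\phi\|_2=1$, that $G_k(\ad)$ acts on $\phi$ by a character, and that $C(g)\phi=c(g)\phi$ for all $g\in G(F_v)$ and almost all $v$. By induction we may assume that the character is non-trivial, so that $\int\phi=0$. Fix $\Sigma$ and put $a_i=\nu_i^\Sigma(\phi)$. We must show that any $e$ consecutive $a_i$ have sum zero.

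\emph{Step 2: a recursion.} Fix $\alpha$, and let $j$ run over large multiples of $n_\alpha$. Let $\phi_j$ and $c_j$ be the averages of $\phi(g\,\cdot)$ and $c(g)$ over $Y_\alpha(j)$. We claim that for every $i$,
\begin{equation}\label{eq:rec}
c_j\,a_{i-\rho_\alpha j}\rightsquigarrow a_i .
\end{equation}
Let $\Sigma_j$ be the union of $\Sigma$ and the places of degree $j$. Let $\mathsf{B}_j$ be the event that $g_v\notin K_v$ for exactly one place $v$ of degree $j$, and that this $g_v$ lies in $Y_{\alpha,v}$. These events are independent, and have probability $\asymp1/j$ by \eqref{eq:pnt} and Lemma \ref{lem:local}. The integrand in \eqref{eq:harm} is bounded by $\|\phi\|_\infty$ and has mean $a_i$. If $\Sigma'\supset\Sigma_j$, its conditional mean on $\mathsf{B}_j$ is $\nu^{\Sigma_j}_{i-\rho_\alpha j}(\phi_j)$. Bessel's inequality, with $\Sigma'$ arbitrarily large, gives
\[
\sum_j\frac1j\,\bigl|\nu^{\Sigma_j}_{i-\rho_\alpha j}(\phi_j)-a_i\bigr|^2<\infty .
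\]

The functions $\phi(g\,\cdot)-c(g)\phi$ belonging to different places are orthogonal. Hence $\|\phi_j-c_j\phi\|_2^2\ll jq^{-j}$. The function $|\phi_j-c_j\phi|$ is invariant under $G_k(\ad)$. By the induction hypothesis, its integral against any $\nu^{\Sigma_j}_{i'}$ is at most $\|\phi_j-c_j\phi\|_1$. Finally $\nu^{\Sigma_j}_{i'}(\phi)=a_{i'}+O(1/j)$ uniformly in $i'$. This follows from \eqref{eq:harm}, because all components of degree $j$ are integral with probability $1-O(1/j)$. We have proved \eqref{eq:rec}.

\emph{Step 3: periodicity.} Put $u=\rho_\alpha n_\alpha$, and consider a class modulo $u$ on which $(a_i)$ is not identically zero. Taking $|a_i|$ close to its supremum on the class in \eqref{eq:rec} shows that $|c_j|\rightsquigarrow1$. If $|c_j|$ is close to $1$, then $\phi(g\,\cdot)$ is close to $c_j\phi$ in $L^2$ for some $g$. Since $g^{p^b}=1$, we get $c_j^{p^b}\rightsquigarrow1$.

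Comparing \eqref{eq:rec} for $(i,j)$ and $(i+u,j+n_\alpha)$ gives $a_ic_{j+n_\alpha}/c_j\rightsquigarrow a_{i+u}$. So $c_{j+n_\alpha}/c_j\rightsquigarrow\zeta$ for some $\zeta$ with $\zeta^{p^b}=1$, and $a_{i+u}=\zeta a_i$ on the class. Thus $(a_i)$ has period $e$.

Suppose that its sum over a period is not zero. Summing \eqref{eq:rec} over a period then gives $c_j\rightsquigarrow1$, for every $\alpha$.

\emph{Step 4: exact invariance.} There is $\epsilon_0>0$ such that, for almost all $v$, every $g\in G(F_v)$ with $\|\phi(g\,\cdot)-\phi\|_2<\epsilon_0$ fixes $\phi$. To see this, let the group generated by $g$ and $K_v$ act on the span of the translates of $\phi$ under it. The $K_v$-fixed vectors of this span are the multiples of $\phi$. So the centre of the image of the group acts by scalars, which are $p^b$-th roots of unity.

If the image is non-trivial, the last non-trivial term of its lower central series contains a non-trivial scalar that is a generator or an iterated commutator of generators. This is a word of bounded length in $g^{\pm1}$ and $K_v$, so it moves $\phi$ by $O(\epsilon_0)$. For $\epsilon_0$ small this is impossible.

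It follows that $1-\re c_j\ge\epsilon_0^2\beta_{\alpha,j}/2$, in the notation of Proposition \ref{prop:purity}. So $\beta_{\alpha,j}\rightsquigarrow0$ for all $\alpha$, and $\phi$ is constant. This contradicts the non-triviality of the character, and completes the induction.
\end{proof}

We return to an arbitrary global function field $F$. By \S\ref{sub:weil}, Proposition \ref{prop:limit} holds for every $\Sigma$ that is a union of fibres over places of $\FF_q(t)$. Choose such a $\Sigma$ with $\Omega=\Omega_\Sigma\times\prod_{v\notin\Sigma}X(F_v)$, and shrink $K$ so that it preserves $\Omega$. Then
\[
q^{-M}\mathsf{N}_\Omega(\rho,M)=\int_{\hh=M}\mathbf{1}_\Omega\,\phi_K\,d\mu
=C_\emptyset\int_{\Omega_\Sigma}(1+|M-\hh(g)|)^{r-1}\,\nu^\Sigma_{M-\hh(g)}(\phi_K(g\,\cdot))\,d\bar\tau_\Sigma(g).
\]
By Proposition \ref{prop:limit} and dominated convergence, the sum of this expression over $e$ consecutive values of $M$ is asymptotic to $C_\emptyset\,\bar\tau_\Sigma(\Omega_\Sigma)M^{r-1}/\vol[G]$. We have $\bar\tau_\Sigma(\Omega_\Sigma)=\tau_X(\Omega)/\tau_X(X(\ad))$, and \eqref{eq:const} gives
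\[
\frac{C_\emptyset}{\vol[G]}=e\,\frac{(\log q)^r}{(r-1)!}\,\alpha^*(X)\,\tau_X(X(\ad)).
\]
This proves the asymptotic formula in Theorem \ref{thm:peyre}, and the limit of $(s-1)^rZ_\rho(s)$ follows by summation. Together with Theorem \ref{thm:main}, it also proves Theorem \ref{thm:summary}. \qed

\end{document}
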